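\documentclass[a4paper,10pt]{article}

\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\def\RR{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\ZZ{\mathbb{Z}}
\def\AA{{\cal A}}
\def\CC{{\cal C}}
\def\tA{\mathsf{A}}
\def\tB{\mathsf{B}}

\title{On the Complexity of the $k$-Level in Arrangements of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Consider $n$ graphs of continuous functions, any two of which cross at
most $s$ times. Their \emph{$k$-level} is the set of crossings that have
exactly $k$ curves below them. For fixed $s$ the $0$-level has almost
linear size, and Chan showed that every level has size
$O(n^{2-1/(2s)})$. The known lower bounds are those for straight lines,
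which are of the form $n^{1+o(1)}$.

We prove that a single level can have $\Omega(s\cdot n^{2-104/s})$
vertices. Hence the largest possible size of a level is
$s\cdot n^{2-\Theta(1/s)}$, up to absolute constant factors and for all
$n$ and~$s$. In particular, no bound $O(n^{2-\varepsilon})$ holds for all
fixed~$s$, and a constant fraction of the $s\binom n2$ possible crossings
can lie on one level exactly when $s=\Omega(\log n)$.

We also show that, for closed curves on the sphere, a level can have
$n^{2-O(1/s)}$ vertices in expectation when the south pole is placed in a
uniformly random cell.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\AA$ be a family of $n$ \emph{curves}, by which we mean graphs of
continuous functions $\RR\to\RR$. A point common to two curves is a
\emph{vertex}. We always assume that the two curves cross there, that no
third curve passes through it, and that no two vertices lie on a vertical
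line. We call $\AA$ an \emph{$s$-arrangement} if any two of its curves
have at most $s$ common points. The \emph{$k$-level} $V_k(\AA)$ is the set
of vertices with exactly $k$ curves strictly below them. We write
$f_{k,s}(n)$ for the largest size of the $k$-level in an $s$-arrangement
of $n$ curves, and we put $f_s(n)=\max_k f_{k,s}(n)$. In other words, if
$n$ points move on a line and each pair changes order at most $s$ times,
then $f_{k,s}(n)$ measures how often the set of the $k+1$ lowest points
can change.

For straight lines, estimating the size of a level is the dual form of the
$k$-set problem. The first upper bound, $O(n^{3/2})$, is due to
Lov\'asz~\cite{Lov71} and to Erd\H{o}s, Lov\'asz, Simmons, and
Straus~\cite{ELSS73}. Dey~\cite{Dey98} lowered it to $O(n^{4/3})$, and a
recent preprint~\cite{Ope26} obtains $O(n^{4/3-\varepsilon})$ for some
$\varepsilon>0$. In the other direction, T\'oth~\cite{Tot01} and
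Nivasch~\cite{Niv08} constructed levels with
$n\cdot e^{\Omega(\sqrt{\log n})}$ vertices.

\subsection{Arrangements of Curves}

Many bounds for lines survive, almost unchanged, the passage to
$s$-arrangements with fixed $s$. The theory of Davenport--Schinzel
sequences shows that the $0$-level has size $n^{1+o(1)}$~\cite{SA95}.
Random sampling then shows that the levels $0,\ldots,k$ together have at
most $(k+1)\cdot n^{1+o(1)}$ vertices~\cite{CS89,Sha91}. So a typical level
is almost linear, whatever the value of~$s$.

Individual levels have been much harder to control. Tamaki and Tokuyama
showed that Dey's bound holds for $s=1$~\cite{TT03}, and they gave the
first subquadratic bound for $s=2$~\cite{TT98}. Chan treated graphs of
polynomials in~\cite{Cha03}. He then proved the first subquadratic bound
for every fixed $s$, namely $f_s(n)=O(n^{2-1/(2s)})$~\cite{Cha05}, and
later improved the exponent slightly~\cite{Cha08}. For algebraic curves of
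bounded degree the exponent does not deteriorate with the degree: the
cutting theorem of Sharir and Zahl~\cite{SZ17} yields
$O(n^{5/3+\varepsilon})$ for every $\varepsilon>0$.

This leaves open whether the exponent for general curves really tends
to~$2$ as $s$ grows. We are not aware of a published lower bound of the
form $n^{1+\varepsilon}$ for any fixed~$s$.

\subsection{Sequences of Sets}

As a vertical line sweeps an arrangement, the $k+1$ lowest curves form a
sequence of sets. Our construction produces this sequence first and the
curves afterwards.

Let $S_1,\ldots,S_N$ be subsets of a finite set $X$, and let $p,q\in X$ be
distinct. For $t=1,\ldots,N$, write the letter $p$ if $S_t$ contains $p$
but not $q$, write the letter $q$ if $S_t$ contains $q$ but not $p$, and
write nothing otherwise. A \emph{change} in a word is a pair of adjacent
letters that differ. We say that $p$ and $q$ \emph{alternate $a$ times} if
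the word just obtained has $a$ changes.

\begin{lemma}\label{lem:realize}
Let $S_1,\ldots,S_N$ be subsets of size $k+1$ of an $n$-element set, with
$S_t\ne S_{t+1}$ for all $t<N$. If any two elements alternate at most $s$
times, then $f_{k,s}(n)\ge N-1$.
\end{lemma}

Translations of this kind between curves and set systems are known; see
Agarwal and Sharir~\cite{AS05} for pseudolines, and Ackerman, Keszegh, and
P\'alv\"olgyi~\cite{AKP20} for curves with more crossings. We prove the
version we need in Section~\ref{sec:realize}.

\subsection{Closed Curves on the Sphere}

Let $\CC$ be a finite family of simple closed curves on $\SS^2$ with
finitely many common points, each of which is a crossing of exactly two
curves. The \emph{distance} from a cell $F$ to a vertex $v$ is the least
number of curves met by the interior of a path from $F$ to~$v$. Once a cell
has been chosen as the \emph{south pole}, the $k$-level is the set of
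vertices at distance exactly $k$ from it.

Chiu, Felsner, Scheucher, Schnider, Steiner, and Valtr~\cite{CFS20} studied
the expected size of the $k$-level when the south pole is a uniformly
random cell. For great-circles and great-pseudocircles they proved the
bound $O((k+1)^2)$. They asked whether the middle level can have
superlinear expected size.

\section{Our Results}

Our main result is that the exponent does tend to $2$, and that it does so
at the rate given by Chan's bound. The proof is in
Section~\ref{sec:lower}.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that for all $s\ge1$, $k\ge0$,
and $n\ge 2k+2$,
\[
  f_{k,s}(n)\ \ge\ c\cdot s\cdot n\cdot (k+1)^{1-104/s}.
\]
\end{theorem}

Thus, for large $s$, one level can be almost as large as the levels
$0,\ldots,k$ can be together. The construction is explicit, and $s$ is
allowed to grow with $n$. Together with Chan's argument it gives the
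following two-sided estimate, which we prove in Section~\ref{sec:upper}.

\begin{theorem}\label{thm:twosided}
There is an absolute constant $c'>0$ such that for all $s\ge1$ and
$n\ge2$,
\[
  c'\cdot s\cdot n^{2-104/s}\ \le\ f_s(n)\ \le\
  \Big(\frac s2+1\Big)\cdot n^{2-1/(2s)}.
\]
In particular, $f_s(n)=\Theta(sn^2)$ if and only if $s=\Omega(\log n)$.
\end{theorem}

More precisely, for every integer $\ell\ge1$ our proof gives
\begin{equation}\label{eq:exponent}
  f_{12\ell+1}(n)=\Omega\big(n^{2\ell/(\ell+\log_2 20)}\big).
\end{equation}
The exponent exceeds $4/3$ for $\ell=9$ and $5/3$ for $\ell=22$. So Dey's
bound fails for curves with $109$ crossings per pair. With $265$ crossings
per pair, the levels are larger than those of algebraic curves of any
fixed degree. For small $s$, and in particular for lines and pseudolines,
we obtain no new bound.
\medskip

In the second part we turn to closed curves, and show that choosing the
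south pole at random does not remove the large level (see
Section~\ref{sec:average}).

\begin{theorem}\label{thm:average}
There is an absolute constant $c''>0$ with the following property. For all
$s\ge2$ and all even $n\ge4$ there are $n$ simple closed curves on
$\SS^2$, any two crossing at most $s$ times, and a number
$k\in\{n/2-2,\,n/2-1\}$ such that the expected size of the $k$-level is at
least
\[
  c''\cdot s\cdot n^{2-208/(s-1)}
\]
when the south pole is a uniformly random cell.
\end{theorem}

These curves are not great-pseudocircles, so Theorem~\ref{thm:average}
does not answer the question of~\cite{CFS20} itself. It shows that a bound
on the number of crossings per pair is not enough to force a small average.

\section{Proof of Lemma~\ref{lem:realize}}
\label{sec:realize}

Let $X$ be the ground set. For $p\in X$ put $\chi_t(p)=0$ if $p\in S_t$,
and $\chi_t(p)=1$ otherwise. For each $t$ let $<_t$ be the linear order on
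$X$ obtained by sorting the vectors
\[
  \big(\chi_t(p),\chi_{t+1}(p),\ldots,\chi_N(p),
       \chi_{N-1}(p),\ldots,\chi_1(p)\big)
\]
lexicographically. Ties are broken by a fixed order on $X$. The first
$k+1$ elements of $<_t$ form the set~$S_t$.

Consider two elements $p,q$ and their word. If the word is empty, all the
orders $<_t$ agree on $p$ and~$q$. Otherwise the smaller of the two in
$<_t$ is the first letter written at time $t$ or later, or the last letter
of the word if nothing is written from time $t$ on. Therefore the number
of indices $t<N$ for which $<_t$ and $<_{t+1}$ disagree on $p,q$ is the
number of changes in the word, which is at most~$s$.

Now assign to $p$ the function whose value at each $t\in\{1,\ldots,N\}$ is
the rank of $p$ in $<_t$, which is linear between consecutive integers,
and which is constant outside $[1,N]$. Perturb the values at the integers
slightly and generically, so that our general position assumptions hold.
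Two graphs cross once over $(t,t+1)$ if $<_t$ and $<_{t+1}$ disagree on
them, and they do not meet there otherwise. Hence the graphs form an
$s$-arrangement.

The set of the $k+1$ lowest curves changes only at vertices of the
$k$-level. It equals $S_t$ at abscissa $t$ and $S_{t+1}\neq S_t$ at abscissa
$t+1$. So the $k$-level has a vertex over each of the $N-1$ intervals
$(t,t+1)$. \qed

\section{Proof of Theorem~\ref{thm:lower}}
\label{sec:lower}

The elements of our ground set are stacked in vertical columns, and each
set consists of the elements below a \emph{profile}. One round of the
construction replaces a sequence of profiles by $\lambda^2$ translated and
sheared copies, and enlarges the ground set only by a factor of
$20\lambda$. The copies are indexed by a $\lambda\times\lambda$ grid. They
have different sizes, and two new columns absorb the difference. The point
is to run through the grid in an order with two features: pairs of old
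columns do not accumulate alternations from round to round, and pairs
involving a new column alternate only $O(\log\lambda)$ times.

Adding elements to restore the balance in a recursive construction is
familiar from~\cite{Tot01,Niv08}. The sheared copies are modelled on the
lines of Elekes's grid example for point--line incidences~\cite{Ele02}.
The order on the grid is Morton's Z-order~\cite{Mor66}.

Throughout this section we put $b=\lfloor (s-1)/2\rfloor$, so that
$2b+1\le s\le 2b+2$.

\medskip

Let $R$ be a positive integer. A \emph{scheme} of \emph{radius} $R$
consists of
\begin{itemize}
\item a set $C\subseteq\{-R,\ldots,R\}$ of \emph{columns};
\item positive integer weights $w_x$, $x\in C$, with $\sum_x w_x\,x=0$,
  whose sum $W$ is even;
\item a sequence $h_1,\ldots,h_N\colon C\to\ZZ$ of \emph{profiles}, with
  $h_t\neq h_{t+1}$ for all $t<N$.
\end{itemize}
We call $W$ its \emph{weight} and $N$ its \emph{length}. For columns
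$x<x'$ and integers $y,y'$, called \emph{thresholds}, we form a word by
writing for $t=1,\ldots,N$ the letter
\[
  \tA\quad\text{if } h_t(x)\ge y \text{ and } h_t(x')<y',
  \qquad\qquad
  \tB\quad\text{if } h_t(x)<y \text{ and } h_t(x')\ge y',
\]
and nothing otherwise. A scheme has to satisfy three conditions.
\begin{enumerate}[(S1)]
\item $\sum_x w_x\,h_t(x)=0$ for every $t$.
\item Every difference $E=h_{t'}-h_t$ of two profiles satisfies
  $|E(x)|\le R$ and $|E(x)-E(x')|\le|x-x'|$ for all $x,x'\in C$.
\item None of the words has $(\tB\tA)^{b+1}$ as a subsequence.
\end{enumerate}

\begin{lemma}\label{lem:sets}
A scheme of radius $R$, weight $W$, and length $N$ yields a sequence of
$N$ subsets of equal size of a set with $WR$ elements, such that
consecutive subsets are distinct and any two elements alternate at most
$s$ times.
\end{lemma}

\begin{proof}
Let $\mu_x=\min_t h_t(x)$. The elements are the triples of integers
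$(x,y,i)$ with $x\in C$, $\mu_x<y\le\mu_x+R$, and $1\le i\le w_x$. Let
$S_t$ consist of the triples with $y\le h_t(x)$. By (S2) we have
$\mu_x\le h_t(x)\le\mu_x+R$. Hence distinct profiles give distinct sets,
and $|S_t|=\sum_x w_x(h_t(x)-\mu_x)$, which by (S1) does not depend
on~$t$.

Two elements of the same column never alternate. For elements $(x,y,i)$
and $(x',y',i')$ with $x<x'$, their word is the word in $\tA$ and $\tB$
defined above. If it had $2b+2$ changes, it would have an alternating
subsequence of length $2b+3$, and this would contain $(\tB\tA)^{b+1}$. So
by (S3) there are at most $2b+1\le s$ changes.
\end{proof}

We start the recursion with the \emph{basic scheme}. It has the columns
$-1$ and $1$, each of weight~$1$, and $2b+2$ profiles, given by $h_t(x)=0$
for odd $t$ and $h_t(x)=x$ for even $t$. Its radius is $1$ and its weight
is $2$. Conditions (S1) and (S2) are clear. An occurrence of
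$(\tB\tA)^{b+1}$ would have to use every time step, so it would have $\tB$
at time $1$ and $\tA$ at time $2$. This is impossible because
$h_2(-1)<h_1(-1)$, and so (S3) holds too.

\medskip

Next we describe the order on the grid. Let $\lambda=2^\ell$ and
$G=\{0,\ldots,\lambda-1\}^2$. We write its points as $(u,v)$, with $u$
horizontal and $v$ vertical. The \emph{dyadic squares} are obtained from
$G$ by repeatedly splitting a square into its four quadrants, down to
single points. The \emph{Z-order} lists the quadrants of every dyadic
square one after the other: lower left, upper left, lower right, upper
right. It has the following properties.
\begin{enumerate}[(Z1)]
\item Every dyadic square is an interval of the order.
\item If $(u,v)$ precedes $(u',v')$, then $u<u'$ or $v<v'$.
\end{enumerate}
The first holds by definition. For the second, take the smallest dyadic
square containing both points. They lie in different quadrants of it, and
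a later quadrant always lies to the right of an earlier one or above it.

\begin{lemma}\label{lem:round}
Let $\ell$ be an integer with $1\le\ell\le b/6$, and let $\lambda=2^\ell$.
If there is a scheme of radius $R$, weight $W$, and length $N$, then there
is a scheme of radius $10\lambda R$, weight $2W$, and length $\lambda^2N$.
\end{lemma}

\begin{proof}
For every $x\in C$ the new scheme has an \emph{inner} column $2\lambda x$
of weight $w_x$. In addition it has two \emph{outer} columns
$\pm10\lambda R$, each of weight $W/2$. The total weight is $2W$, and the
weighted sum of the columns is zero.

The new time steps are the triples $(u,v,t)$ with $(u,v)\in G$ and
$1\le t\le N$. They are sorted first by the Z-order of $(u,v)$ and then
by~$t$. The $N$ time steps with a given $(u,v)$ form a \emph{block}. The
profile at time $(u,v,t)$ is defined by
\begin{align*}
  g_{u,v,t}(2\lambda x)   &= h_t(x)+(2R+x)\,u-(2R-x)\,v \qquad (x\in C),\\
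  g_{u,v,t}(-10\lambda R) &= -4R\,u,\\
  g_{u,v,t}(10\lambda R)  &= 4R\,v .
\end{align*}
Consecutive profiles in one block differ on an inner column, and profiles
in different blocks differ on an outer column.

Since $\sum_x w_xh_t(x)=0$ and $\sum_x w_x\,x=0$, the inner columns
contribute $2RW(u-v)$ to the weighted sum of $g_{u,v,t}$. The outer columns
contribute $-2RW(u-v)$. This proves (S1).

For the other two conditions, consider a difference
$D=g_{u',v',t'}-g_{u,v,t}$. Put $\alpha=u'-u$, $\beta=v'-v$, and
$E=h_{t'}-h_t$. For $x,x'\in C$ we have
\begin{align}
  D(2\lambda x) &= E(x)+(2R+x)\,\alpha-(2R-x)\,\beta, \label{eq:value}\\
  D(2\lambda x')-D(2\lambda x)
                &= E(x')-E(x)+(\alpha+\beta)(x'-x). \label{eq:slope}
\end{align}
The coefficients $2R+x$ and $2R-x$ lie between $R$ and $3R$, and their sum
is $4R$.

As $|\alpha|,|\beta|\le\lambda-1$, equation~\eqref{eq:value} gives
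$|D|\le R+4R(\lambda-1)\le4\lambda R$ on the inner columns. The bound
$4\lambda R$ also holds on the outer columns. An outer column is at
distance at least $8\lambda R$ from every other column, so (S2) holds for
all pairs involving an outer column. For two inner columns, the absolute
value of~\eqref{eq:slope} is at most $(2\lambda-1)|x'-x|$, which is less
than their distance. This proves (S2).

Condition (S3) follows from the next two claims.

\medskip
\noindent{\bf Claim 1.} \emph{The word of two inner columns does not have
$(\tB\tA)^{b+1}$ as a subsequence, for any thresholds.}
\smallskip

Let the columns be $2\lambda x<2\lambda x'$. Suppose that a letter $\tB$ is
written at time $(u,v,t)$, and that a letter $\tA$ is written at a time
$(u',v',t')$ in a later block. Then
\begin{equation}\label{eq:backward}
  D(2\lambda x)>0>D(2\lambda x').
\end{equation}
If $\alpha+\beta\ge1$, then \eqref{eq:slope} is nonnegative because
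$E(x')-E(x)\ge-(x'-x)$. This contradicts~\eqref{eq:backward}. So
$\alpha+\beta\le0$. By (Z2) one of $\alpha,\beta$ is positive, and hence
the other is negative. If $\alpha\ge1$ and $\beta\le-1$,
then~\eqref{eq:value} gives $D\ge-R+4R>0$ on all inner columns. If
$\alpha\le-1$ and $\beta\ge1$, it gives $D\le R-4R<0$ on all inner
columns. Both cases contradict~\eqref{eq:backward}.

Thus no $\tB$ is followed by an $\tA$ in a later block. An occurrence of
$(\tB\tA)^{b+1}$ begins with $\tB$ and ends with $\tA$, so it would lie
within a single block. Within a block, the new profiles on the inner
columns are the old profiles plus a fixed integer function. The letters
written there form a word of the old scheme, for shifted thresholds. The
claim now follows from (S3) for the old scheme.

\medskip
\noindent{\bf Claim 2.} \emph{If at least one of two columns is outer, then
their word has at most $12\ell$ changes, for any thresholds.}
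\smallskip

The height of an outer column is constant during a block, so no block
produces both letters. Call a dyadic square \emph{mixed} if its blocks
together produce both letters. Assign each change to the smallest dyadic
square containing the blocks of its two letters. This square is mixed, and
the two blocks lie in different quadrants of it. By (Z1) the four quadrants
occupy consecutive intervals of time, so at most three changes are
assigned to any square. A mixed square has side length
$\sigma\in\{2,4,\ldots,2^\ell\}$. It therefore suffices to show that there
are at most four mixed squares for each~$\sigma$.

During the time steps of a mixed square, each of the two columns is at some
moment below its threshold and at some moment at or above it. If the left
outer column is one of the two, there is thus an integer $u_0$, depending
only on its threshold, such that every mixed square has points with
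$u\le u_0$ and points with $u>u_0$. Then all mixed squares of side $\sigma$
have the same range of~$u$. Likewise, if the right outer column is one of
the two, they all have the same range of $v$. So if both columns are outer,
there is at most one mixed square of side $\sigma$.

Suppose that the columns are the left outer column and the inner column
$2\lambda x$. Let $Q$ and $Q'=Q+(0,j\sigma)$, with $j\ge1$, be mixed squares
of side $\sigma$. Choose a time $(u,v,t)$ in $Q$ at which the inner column
is below its threshold, and a time $(u',v',t')$ in $Q'$ at which it is not.
Then $|\alpha|\le\sigma-1$ and $\beta\ge(j-1)\sigma+1$,
and~\eqref{eq:value} gives
\[
  0<D(2\lambda x)\le R+3R(\sigma-1)-R\big((j-1)\sigma+1\big)
   =R\big((4-j)\sigma-3\big).
\]
Hence $j\le3$, and there are at most four mixed squares of side $\sigma$.

Finally, suppose that the columns are $2\lambda x$ and the right outer
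column. Let $Q$ and $Q'=Q+(j\sigma,0)$, with $j\ge1$, be mixed squares of
side $\sigma$. This time choose $(u,v,t)$ in $Q$ at which the inner column
is at or above its threshold, and $(u',v',t')$ in $Q'$ at which it is
below. Then $\alpha\ge(j-1)\sigma+1$ and $|\beta|\le\sigma-1$, so
\[
  0>D(2\lambda x)\ge -R+R\big((j-1)\sigma+1\big)-3R(\sigma-1)
   =-R\big((4-j)\sigma-3\big).
\]
Again $j\le3$. This proves Claim~2.

\medskip
A word with the subsequence $(\tB\tA)^{b+1}$ has at least $2b+1$ changes,
whereas $12\ell\le2b$. So the two claims establish (S3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:round} to the basic scheme $r'\geq 0$ times, with
parameters whose sum is $L$. The result has weight $2^{r'+1}$, radius
$10^{r'}2^L$, and length $N=(2b+2)4^L$. By Lemma~\ref{lem:sets} we get a
sequence of $N$ sets on a ground set of size
\[
  m=2\cdot20^{r'}\cdot2^L,
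  \qquad\text{and}\qquad
  N=\frac{(2b+2)\,m^2}{4\cdot400^{r'}}\ \ge\ \frac{s\,m^2}{4\cdot400^{r'}} .
\]

We first show how to reach the prescribed values of $n$ and $k$, assuming
that $m\le k+2$. The $N\ge2$ sets have a common size $\kappa$ and are not
all equal, so $1\le\kappa\le m-1\le k+1$. Among $n$ elements, reserve
$k+1-\kappa\le k$ elements to be put into every set. At least
$n-k\ge\max\{m,n/2\}$ elements remain. From them we form
$q=\lfloor(n-k)/m\rfloor\ge n/(4m)$ disjoint groups of size $m$. Run the
sequence on each group in turn, always adding the reserved elements. This
gives $qN$ sets of size $k+1$, and consecutive ones are distinct. Two
elements of the same group alternate at most $s$ times, two elements of
different groups alternate at most once, and no other pair alternates. By
Lemma~\ref{lem:realize},
\begin{equation}\label{eq:count}
  f_{k,s}(n)\ \ge\ qN-1\ \ge\ \frac{nN}{8m}\ \ge\
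  \frac{s\,n\,m}{32\cdot400^{r'}} .
\end{equation}

It remains to choose the rounds. If $s\le12$, take $r'=0$ and $m=2$. Then
\eqref{eq:count} gives $sn/16$, which suffices because
$(k+1)^{1-104/s}\le1$.

For $s\ge13$ put $\ell=\lfloor(s-1)/12\rfloor$, so that $1\le\ell\le b/6$.
Let $r\ge0$ be the largest integer with $2(20\cdot2^\ell)^r\le k+2$, and
perform $r$ rounds with parameter $\ell$. The ratio
\[
  \rho=\frac{k+2}{2(20\cdot2^\ell)^r}
\]
satisfies $1\le\rho<20\cdot2^\ell$. If $\rho\ge40$, perform one further
round with parameter $\lfloor\log_2(\rho/20)\rfloor$, which lies between
$1$ and $\ell$. In either case $(k+2)/40<m\le k+2$ and $r'\le r+1$. Put
\[
  \gamma=\frac{2\log_220}{\ell+\log_220}.
\]
Then $400^r=(20\cdot2^\ell)^{\gamma r}\le(k+1)^\gamma$, and
\eqref{eq:count} becomes
\begin{equation}\label{eq:final}
  f_{k,s}(n)\ \ge\ \frac{s\,n\,(k+1)^{1-\gamma}}{32\cdot40\cdot400}.
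\end{equation}
Finally, $12\ell\ge s-12$ and $4.32<\log_220<4.33$, so
$\gamma\le104/(s+39)<104/s$. The theorem follows with $c=10^{-6}$.
\end{proof}

Taking $k+1=\lfloor n/2\rfloor$ in~\eqref{eq:final}
gives~\eqref{eq:exponent}.

\section{Proof of Theorem~\ref{thm:twosided}}
\label{sec:upper}

For the lower bound, apply Theorem~\ref{thm:lower} with
$k+1=\lfloor n/2\rfloor\ge n/3$. This gives the claim with $c'=c/3$.

The upper bound is Chan's~\cite{Cha05}. We repeat his argument because we
need the dependence on $s$. Fix an $s$-arrangement $\AA$ of $n$ curves and
a level $k$. For $i\ge1$ let
\[
  t_i=\sum_{|j-k|<i}|V_j(\AA)| .
\]
Sweep the arrangement from left to right. Say that a curve is \emph{in the
band} while its rank from the bottom lies between $k-i+2$ and $k+i+1$. The
band holds at most $2i$ curves at a time, and $t_i$ counts the crossings of
two curves that are both in the band. A curve enters the band exactly at
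the vertices of the levels $k-i$ and $k+i$, so there are $t_{i+1}-t_i$
entries.

At most $s\binom{2i}{2}$ of the $t_i$ crossings involve two curves that
have both stayed in the band since the start of the sweep. Charge every
other crossing to the most recent entry of either of its two curves. The
other curve was in the band at the moment of that entry, so each entry is
charged at most $s(2i-1)$ times. Therefore
\[
  t_i\ \le\ s(2i-1)\,(t_{i+1}-t_i+i).
\]
With $\varepsilon=1/(2s)$ this implies
$(1+\varepsilon/i)\,t_i\le t_{i+1}+i$. Since
$(1+1/i)^\varepsilon\le1+\varepsilon/i$, we obtain
\[
  \frac{t_i}{i^\varepsilon}\ \le\
  \frac{t_{i+1}}{(i+1)^\varepsilon}+i^{1-\varepsilon}.
\]
Summing over $i=1,\ldots,n-1$ and using $t_n\le s\binom n2$ gives
$|V_k(\AA)|=t_1\le(s/2+1)\,n^{2-\varepsilon}$.

The last statement of the theorem follows from the two bounds, because
$n^{1/s}$ is bounded if and only if $s=\Omega(\log n)$. \qed

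\section{Proof of Theorem~\ref{thm:average}}
\label{sec:average}

Put $n'=n/2$ and $j=\lfloor n'/2\rfloor-1$. By Theorem~\ref{thm:lower} there
is an $(s-1)$-arrangement $\AA$ of $n'$ curves whose $j$-level has size
\[
  M\ \ge\ \frac c3\,(s-1)\,(n')^{2-104/(s-1)}
   \ \ge\ \frac c{24}\,s\,n^{2-104/(s-1)} .
\]
Each vertex of this level is the leftmost point of a cell with $j+1$ curves
below it. These $M$ cells are distinct, and only the last of them is
unbounded.

Restrict the curves to a vertical strip containing all vertices. Continue
them through a second strip on the right, where they return to their
initial order and each pair crosses at most once. Then join the two ends of
every curve by an arc that passes above the whole picture, using pairwise
disjoint nested arcs. We obtain $n'$ simple closed curves, any two of which
cross at most $s$ times. A point of the first strip that lies below all the
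arcs is enclosed by exactly those curves of $\AA$ that pass below it. From
such a point one reaches the outer cell by going straight down.

Let $\CC$ consist of two copies of this family, placed side by side, and
regard the plane as part of $\SS^2$. Let $F$ be a cell of the first copy
that comes from one of the $M$ cells above, and let $v$ be one of the $M$
vertices of $V_j(\AA)$ in the second copy. Then $F$ is separated from $v$
by $j+1$ curves of the first copy and by $j$ curves of the second. No other
curve is met by the interior of the path that goes straight down from $F$,
through the outer cell, and straight up to $v$. So the distance from $F$ to
$v$ is exactly $k=2j+1$, which is $n'-1$ or $n'-2$.

We have found $M^2$ pairs of a cell and a vertex at distance $k$. The
family $\CC$ has at most $sn^2/4$ vertices, so by Euler's formula it has at
most $sn^2/4+n+1\le sn^2$ cells. The expected size of the $k$-level is
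therefore at least
\[
  \frac{M^2}{sn^2}\ \ge\ \Big(\frac c{24}\Big)^2\,s\,n^{2-208/(s-1)} .
\]
This proves the theorem. \qed

\section{Discussion}

Let $\alpha_s=\limsup_{n\to\infty}\log f_s(n)/\log n$ be the exponent of
the level problem for $s$ crossings. Theorem~\ref{thm:twosided} determines
the order of $2-\alpha_s$, since
\[
  \frac12\ \le\ s\,(2-\alpha_s)\ \le\ 104 .
\]
Our constant comes from the factor $20$ lost in each round and from the
twelve changes per dyadic scale in Claim~2. We have chosen both for the
sake of a short proof.

\begin{question}
Does $s\,(2-\alpha_s)$ converge as $s\to\infty$, and if so, to what limit?
\end{question}

Our curves are polygonal, and the number of their pieces grows with $n$.
For large $s$ something of this kind is unavoidable, since by~\cite{SZ17}
algebraic curves of bounded degree cannot have such large levels. Many
estimates for moving points are proved using only that each pair changes
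order a bounded number of times. Theorem~\ref{thm:lower} shows that this
assumption alone gives no bound $O(n^{2-\varepsilon})$, with $\varepsilon$
independent of $s$, on the number of changes of the median.

\medskip

The construction gains only when $\lambda$ is large compared with the
constant loss per round, and so it says nothing about the first few values
of $s$. We know that $\alpha_1\le4/3$ by~\cite{TT03} and that
$\alpha_{109}>4/3$ by~\eqref{eq:exponent}.

\begin{question}
What is the smallest $s$ with $\alpha_s>4/3$? In particular, does Dey's
bound fail already for $s=2$?
\end{question}

\end{document}
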